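# CLASSIFICATION OF ALTERNATING LINKS WITH GIVEN TUNNEL NUMBER OR BRIDGE NUMBER

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The genus and the crossing number of a knot are visible in any reduced alternating diagram. Lackenby has asked whether the tunnel number and the bridge number can also be detected from such a diagram [13, §7]. He settled the first case in [11]: an alternating knot has tunnel number one exactly when it is a two-bridge knot or a Montesinos knot $(e;p/q,\pm1/2,p'/q')$ with $q,q'$ odd. In this paper we show that there is a finite classification of this kind for every value of the tunnel number, and for every value of the bridge number.

By a *prime alternating diagram* we mean a connected reduced alternating diagram in which no simple closed curve meets the diagram twice and has crossings on both sides. These are the reduced alternating diagrams of prime non-split links [16].

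**Definition.** A *box* is a rectangle or an annulus in the 2-sphere, with $k$ points marked on each of its two ends, together with a bijection between these two sets of points. A *template* is a link diagram drawn in the complement of finitely many disjoint boxes and ending at the marked points. A *filling* of the template is obtained by drawing, in each box, a braid that induces the given bijection. Braids in a rectangle have $k-1$ generators, and braids in an annulus have $k$.

**Theorem 1.** *For each $n$, there is a finite set $\mathcal T_n$ of templates with the following properties.*

(i) *Every filling of a template in $\mathcal T_n$, alternating or not, has tunnel number at most $n$.*

(ii) *Every prime alternating diagram of a link with tunnel number at most $n$ is a filling of a template in $\mathcal T_n$.*

*The same holds with bridge number in place of tunnel number.*

The classification in [11] has this form. A rational tangle is a four-strand annular box around a tangle with no crossings, and the condition that $q$ is odd is a condition on the bijection. Theorem 1 says that, for any $n$, no finer information about the braids is ever needed.

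**Corollary 2.** *For each $n$, there is an algorithm that takes a prime alternating diagram and decides whether the link has tunnel number $n$, in time linear in the number of crossings. The same holds for bridge number.*

Beyond [11], earlier exact results concern special families. These include Montesinos links ([2], [14]), three-bridge arborescent links [9], and alternating knots with at most twelve crossings [5]. The tunnel number of a hyperbolic link is computable [12], but that algorithm comes with no polynomial time bound. The nearest analogue of Theorem 1 is Stoimenow's theorem that the alternating knots of a given genus arise from finitely many diagrams by twisting [20].

Our constants are computable but enormous, and we do not write down $\mathcal T_n$ for any $n\ge2$. For tunnel number, we do show that $\mathcal T_n$ can be computed from $n$. We do not treat the tunnel number of composite links.

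The two invariants are handled together. A *$(g,b)$-decomposition* of a link is a genus $g$ Heegaard surface for $S^3$ that meets every component and cuts the link into $b$ trivial arcs on each side. Let $\mathcal P$ be either the property of having tunnel number at most $n$, or the property of having a $(g,b)$-decomposition. In the second case put $n=g+b-1$. We prove Theorem 1 for each such $\mathcal P$; bridge number is the case $g=0$.

The *depth* of a braid word is the largest number of consecutive subwords that each involve every generator.

**Theorem 3.** *A prime alternating diagram with property $\mathcal P$ is a filling of a template whose number of boxes and crossings is bounded by a computable function of $n$. Each box has at most $2n+2$ strands.*

**Theorem 4.** *There is a computable function $d(n,r)\geq 3$ with the following property. Let a prime alternating diagram with property $\mathcal P$ be a filling of a template with $r$ boxes, each having at most $2n+2$ strands. If every braid has depth at least $d(n,r)$, then every filling of this template has property $\mathcal P$.*

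Theorem 1 follows from these. Start with the template given by Theorem 3. Suppose that it has $r$ boxes, and that one of the braids has depth less than $d=d(n,r)$. This braid is a product of at most $d$ words that each omit a generator, separated by single crossings. Such a word in an annulus fits in a rectangle, and such a word in a rectangle fits in two rectangles with fewer strands. So the box can be replaced by at most $2d$ simpler boxes and fewer than $d$ crossings.

This process cannot continue for ever, and at each stage there are finitely many possibilities for the numbers and types of boxes. By König's lemma, it ends with a template whose size is bounded by a computable function of $n$, and to which Theorem 4 applies. Let $\mathcal T_n$ consist of the templates within this size bound that have a filling as in Theorem 4. This proves Theorem 1.

We now outline the rest of the paper. In §2 we bound the complexity of a surface in the link exterior, using combinatorial area and an argument of Menasco [16]; compare [7]. As in [11], this is combined with the ideas of Rubinstein [17] and Stocking [19]. However, a single almost normal surface is not enough. In §3 we construct an entire sweepout in which every level meets all but boundedly many crossings only in tubes along the link. In §4 we show that a portion of the diagram with product exterior is a braid.

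In §5 we watch the sweepout pass along a long narrow portion of the diagram. Part of it must be a braid, whose cross-section lies in a level surface. The braid can then be changed freely, which gives Theorem 4. A related phenomenon, for large subsurface distance, appears in [10]. Theorem 3 and the algorithms are in §6.

## 2. Standard surfaces in alternating link exteriors

Let $D$ be a prime alternating diagram of a link $L$ with exterior $M$. We may assume that $D$ has at least three crossings. Then two regions share at most one edge. The four regions at a crossing are distinct, and they are not all bigons.

We regard $M$ as a cobordism from a surface $R_-$ to a surface $R_+$. For tunnel number, $R_-=\partial M$ and $R_+=\emptyset$. For $(g,b)$-decompositions, choose one edge of $D$ on each component of $L$, and place there a positive even number of meridians, called *sutures*, with $2b$ in all. Thin annuli around the sutures form the vertical boundary. The remaining annuli lie alternately in $R_-$ and $R_+$, with the long ones in $R_-$.

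Let $c_i$ be the number of index $i$ critical points of a Morse function on this cobordism, and let $h$ be the minimum of $c_1-c_0$. Rearranging handles shows that $\mathcal P$ holds if and only if $h\le n$, for some choice of sutures in the second case. The word *bounded* will mean bounded by a computable function of $n$.

Menasco [15] divides $M$ into two truncated polyhedra $B_+$ and $B_-$, above and below the diagram. The faces are the regions of $D$. The edges are the vertical arcs $\tau_c$ at the crossings $c$, and we write $T$ for their union. Each polyhedron has a copy of $D$ as its boundary graph. Suppose that an edge $e$ of $D$ is over at the crossing $o(e)$ and under at $u(e)$.

- In $B_+$, the edge $e$ is a copy of $\tau_{u(e)}$, with its top end at the vertex $u(e)$.
- In $B_-$, the edge $e$ is a copy of $\tau_{o(e)}$, with its bottom end at the vertex $o(e)$.

All surfaces below are in general position, and have one boundary meridian at each suture. The points where a surface meets $T$ are its *saddles*. Its *arcs* are its arcs of intersection with the faces. An arc is *returning* if both its ends lie on the same $\tau_c$.

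**Definition.** A surface is *standard* if it meets the faces only in arcs and meets the polyhedra in discs. The *length* $\ell(Q)$ of such a disc $Q$ is its number of corners. There are four corners at each saddle, and two at each endpoint of an arc on $\partial M$. A disc is *peripheral* if its boundary encircles a vertex, crossing the four edges there once each.

**Lemma 5.** *Let $G$ be a standard surface with $\chi(G)\ge -m$, with at most $m$ boundary curves and at most $m$ returning arcs. Then the total length of its non-peripheral discs is at most a universal constant times $m$.*

*Proof.* Counting cells gives
$$\sum_Q(\ell(Q)-4)=-4\chi(G).\tag{1}$$
Call a disc *exceptional* if it has a returning arc, meets $\partial M$, or has length greater than four. The dual graph of $D$ is simple and bipartite, so every other disc has length exactly four. By (1), the exceptional discs have total length $O(m)$.

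Call the remaining non-peripheral discs *squares*. A square has its corners at four different crossings. For if it met both copies of $\tau_c$, it would pass through the four regions at $c$, and so be peripheral.

We claim that every square $Q$ shares an arc with a disc that is not a square. Say $Q\subset B_+$. View its four arcs in $\partial B_-$. Join consecutive arcs by running down one copy of the relevant $\tau_c$ to the vertex $c$ and back up the other copy. This gives a simple closed curve $\hat Q$. Since $D$ is alternating, the downward directions on the sides of a face are coherent around that face. So $\hat Q$ crosses the boundary of the adjacent disc of $B_-$ along each of the four arcs.

Suppose that these four adjacent discs are squares. The boundaries of all the squares in $B_-$ meet one side of $\hat Q$ in disjoint arcs. An outermost one joins two consecutive points of intersection with $\hat Q$. These give two corners of one square at the same crossing. This contradiction proves the claim.

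Only $O(m)$ squares share an arc with an exceptional disc. Suppose instead that $Q\subset B_+$ shares an arc with a peripheral disc around the vertex $c$ of $B_-$. This arc runs from a saddle $\sigma$ on $\tau_c$ to some $\tau_{o(e)}$ with $u(e)=c$. The other disc of $B_-$ at $\sigma$ is not peripheral around $c$, since otherwise the next arc of $Q$ would also end on $\tau_{o(e)}$.

It remains to count such saddles $\sigma$. Suppose that there are $q$ peripheral discs around $c$, and $x$ exceptional corners on $\tau_c$. Any disc enclosed by a peripheral disc is peripheral or exceptional. So on each copy of $\tau_c$, these $q$ discs use $q$ of the lowest $q+x$ saddles. Hence at most $2x$ saddles are used on just one copy. Summing over $c$ gives $O(m)$. $\square$

Now let $G$ be a standard level surface of a Morse function on $M$.

**Definition.** A crossing $c$ is *clean* for $G$ if no edge at $c$ carries sutures, and every disc of $G\cap B_+$ meeting $\tau_c$ is peripheral. Otherwise it is *dirty*. At a clean crossing, the discs around the vertex $c$ account for the highest saddles on $\tau_c$, and the discs around neighbouring vertices account for the rest. The component of $\tau_c-G$ between these two groups is the *middle* of $\tau_c$. We *label* $c$ with $+$ or $-$ according as the middle is above or below $G$.

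The top of $\tau_c$ lies in $R_-$. So the label is $+$ exactly when the number of peripheral discs around the vertex $c$ of $B_+$ is odd. We need three further observations.

**(a)** If both ends of an edge $e$ are clean, their middles lie in the same component of $\Phi-G$, for each face $\Phi$ beside $e$. In particular they have the same label.

**(b)** Through the middle of a clean crossing, there is a meridian of $L$ disjoint from $G$.

For both of these, follow a parallel copy of the outermost peripheral disc around the relevant vertex, or the vertex itself if there is no such disc.

**(c)** If $c$ is clean for two disjoint surfaces, the two middles intersect. This is because disjoint peripheral discs around different vertices cut off disjoint balls. So $c$ cannot be labelled $-$ for the lower surface and $+$ for the upper one.

## 3. Sweeping across the diagram

**Proposition 6.** *Suppose that $h\le n$. Then there is a Morse function with $c_1-c_0\le n$, and an increasing sequence of its regular levels $G_0,\dots,G_s$, with $G_0$ parallel to $R_-$ and $G_s$ parallel to $R_+$, such that the following hold for a bounded number $C$.*

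(i) *Each $G_j$ is standard, has no sphere components, has $\chi(G_j)\ge-2n$, and has at most $C$ dirty crossings.*

(ii) *For each $j$, at most $C$ crossings are labelled $+$ for $G_j$ and $-$ for $G_{j+1}$.*

(iii) *At most $C$ of the regions between consecutive levels fail to be products.*

We use two standard results about cobordisms with vertical boundary, which is the setting of [4]. A Heegaard splitting is *strongly irreducible* if it has compression discs on both sides, and any two on opposite sides intersect.

- A cobordism with a strongly irreducible splitting is irreducible, and its upper and lower boundaries are incompressible [4].
- Take a handle decomposition of an irreducible cobordism whose upper and lower boundaries are incompressible. Without increasing $c_1-c_0$, it can be changed into a generalised Heegaard splitting of the following kind. The thin surfaces are incompressible and contain no spheres. Each region between consecutive thin surfaces consists of products and at most one component with a strongly irreducible splitting [18].

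We apply these in the complement of $T$, as in the thin position of Hayashi and Shimokawa [8].

*Proof of Proposition 6.*

**Step 1.** Untelescoping in the complement of $T$.

Take a Morse function realising $h$ that is generic on $T$. The manifold $X=M-\operatorname{int}\mathcal N(T)$ is a handlebody. Make it a cobordism whose lower boundary is $R_-\cap X$ together with an annulus on $\partial\mathcal N(T)$ for each minimum of $T$. Define the upper boundary similarly, using the maxima.

Then $X$ inherits a handle decomposition, with one extra 1-handle for each minimum and one extra 2-handle for each maximum. Conversely, a handle decomposition of $X$ gives one of $M$, with a 0-handle for each lower annulus and a 3-handle for each upper annulus. So changes that do not increase $c_1-c_0$ in $X$ do not increase it in $M$.

The upper and lower boundaries of $X$ are incompressible. Indeed, $\partial M\cap X$ and the annuli retract to graphs that immerse in the graph dual to the faces, because the four faces at a crossing are distinct. So we obtain a generalised Heegaard splitting of $X$ as above, with thin surfaces $S_i$ and thick surfaces $H_i$.

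**Step 2.** The thin surfaces.

Isotope the $S_i$ to meet the faces minimally. They then meet the faces in arcs and the polyhedra in discs. Suppose that a component has a returning arc. An innermost one gives a boundary-compression towards $\partial\mathcal N(T)$, so this incompressible component is a boundary-parallel annulus. In $M$, it caps off to a sphere bounding a ball that meets $T$ in an unknotted arc. Delete all such spheres and everything inside them. This does not increase $c_1-c_0$.

Now regard all the surfaces as lying in $M$. The $S_i$ are standard with no returning arcs, so by (1) they contain no spheres. The first and last are push-offs of $R_-$ and $R_+$.

Each region $W$ between a thick and a thin surface is a *$T$-compression body*. This means that it is built from a product on the thin surface, in which $T$ is vertical, and balls meeting $T$ in at most one unknotted arc, by attaching 1-handles disjoint from $T$. It follows that the $H_i$ contain no spheres. Since $\chi(R_-)=0$ and $c_1-c_0\le n$, we have $\chi(H_i)\ge-2n$.

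We call a component of intersection of $W$ with a face a *piece*. The following condition will be needed.

$(*)$ *$W$ meets the polyhedra in balls. Each piece is a disc, and it meets each $\tau_c$ in at most one interval.*

Under $(*)$, every returning arc cuts off a piece that is a half-disc.

**Step 3.** The thick surfaces.

We replace each $H_i$ by two disjoint standard surfaces $G_-$ and $G_+$, obtained from it by isotopy and by compressing downwards and upwards respectively. They will have boundedly many returning arcs, and the same arcs with boundedly many exceptions. The $T$-compression bodies below $G_-$ and above $G_+$ will satisfy $(*)$.

In the product components, we use copies of the lower thin surface. So let $N$ be the remaining component, with strongly irreducible surface $H$. Sweep out $N$ between its two spines by copies $H_t$ of $H$, transverse to $T$ and generic with respect to the faces.

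Call an essential curve on $H_t-T$ *visible* if it misses the faces, or bounds a thin neighbourhood of a returning arc. Say that $t$ is *low* if some visible curve bounds a disc below $H_t$ that misses $T$. Define *high* similarly. A small meridian of a spine shows that early values are low and late values are high.

Suppose first that some generic $t$ is neither. Then innermost closed curves of $H_t$ in the faces are inessential, and we remove them by isotopy. This creates no new visible curves. The surface is then standard, and it has no returning arc, since an innermost one would make $t$ low or high. Take $G_\pm$ to be two copies of it.

Otherwise there are a low value $t_-$ and a high value $t_+\ge t_-$ with at most one tangency between them. Compress $H_{t_-}$ downwards and $H_{t_+}$ upwards along the visible curves, giving $G_-$ and $G_+$. A visible curve meets the faces in at most six points. So $G_-$ and $G_+$ have the same arcs, with boundedly many exceptions.

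By [4], the region between $G_-$ and $G_+$, with $T$ removed, is irreducible and has incompressible upper and lower boundaries. This remains true after further outward compressions. We can therefore remove the closed curves of $G_\pm$ in the faces, innermost first, by an outward compression or an isotopy. We then compress outwards within the polyhedra until only discs remain, discarding spheres that have no arcs. None of this changes the arcs.

We claim that the half-disc cut off by a returning arc of $G_+$ always starts on the upper side of $G_+$. If not, take an innermost counterexample. Its half-disc misses $\partial N$, which has no returning arcs. Push $G_+$ upwards across the returning arcs inside it. The frontier of a neighbourhood of the half-disc is then a disc below the new surface. By [4], this is not a compression disc. So the part of $N$ below the new surface is a ball. This forces $N$ to be closed, which is absurd.

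The symmetric claim holds for $G_-$, and these claims give $(*)$. They also show that an arc common to $G_-$ and $G_+$ is not returning. So there are boundedly many returning arcs.

**Step 4.** Moving from a thick surface to a thin one.

Let $G$ be one of $G_\pm$. Let $W$ be the $T$-compression body between it and the adjacent thin surface $S$. We shrink $W$ by two moves.

**(A)** If a piece is a half-disc bounded by a returning arc, push $G$ across it. This removes an interval of $T$ from $W$.

**(B)** If a piece contains two different arcs of the same disc of $G$, boundary-compress this disc along an arc in the piece that joins them.

After each move, $W$ still meets the polyhedra in balls and the faces in discs. So any closed curve in a face, and any non-disc component in a polyhedron, can be compressed into $W$. We do this, and discard spheres with no arcs. Then $G$ is standard again, $W$ is a $T$-compression body, and $(*)$ persists because pieces only shrink or split.

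Move (A) reduces the number of saddles. Move (B) preserves it and increases the number of pieces. So the process ends.

At the end, no piece contains two arcs of $G$. For suppose that a path in a piece joins two such arcs. As $W-T$ is a union of compression bodies, this path is homotopic into $G-T$, relative to its ends. Make the homotopy transverse to the faces, remove closed curves from their preimage, and consider an outermost arc. Its image lies in a piece and joins two arcs of one disc of $G$. These coincide, since (B) is unavailable, so the homotopy can be simplified. Eventually we find that (B) applies to the original piece, a contradiction.

Every interval of $T\cap W$ has an end on $G$, and (A) is unavailable. So each piece is a rectangle between an arc of $G$ and an arc of $S$. Thus $W$ is a product, and $G$ has the same arcs as $S$.

**Step 5.** The order of the moves.

Call the first surface, and each surface with no returning arc, a *base*. By Lemma 5, a base has boundedly many dirty crossings. Starting from a base, *mark* the middle of each clean crossing. If the base has no returning arc, make one move (B). Then make moves (A) until the next base is reached, using an unmarked interval whenever possible. We *keep* the bases, and the surfaces at which no unmarked interval can be used.

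Consider the surface just before these moves (A) begin. Call $c$ *good* if, in each face at $c$, the crossing $c$ and its neighbours on that face are marked, and their marked intervals lie in one component of the complement of the surface. Move (B) separates at most two adjacent pairs of marked intervals. So by (a), all but boundedly many crossings are good.

Let $Y$ be the set of crossings whose marked interval has been removed so far. Suppose that a good crossing $c$ joins $Y$, using a half-disc in a face $\Phi$. The marked intervals of its neighbours on $\Phi$ began in the same piece, so they have already been removed. Thus two of the four edges at $c$ lead into $Y$, and the number of edges leaving $Y$ does not increase. Hence this number is always bounded.

At a kept surface other than a base, each returning arc cuts off a marked interval. Its crossing is either not good, or is joined to $Y$ by an edge leaving $Y$. So there are boundedly many returning arcs. By Lemma 5, there are boundedly many dirty crossings.

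Now let $G$ and $G'$ be consecutive kept surfaces, with $W'\subset W$. At most one marked interval is removed between them. Suppose that $c$ is good, that $c$ and its neighbours are clean for both surfaces, and that the middle of $\tau_c$ lies in $W$ for $G$ but not in $W'$ for $G'$.

Let $\Phi$ be a face at $c$ that is not a bigon. Two disjoint connected subsets of $\Phi$ cannot both meet $\tau_c$ and its two neighbouring crossing arcs. By (a), some piece of $W$ meets all three. So this piece lies in the component that originally contained the three marked intervals, and by $(*)$ it contains them. Similarly, some component of $\Phi-W'$ meets all three crossing arcs, so one of these intervals has been removed from $W'$. Hence the removed interval is at $c$ or at a neighbour of $c$. This shows that boundedly many labels change between $G$ and $G'$.

**Step 6.** Conclusion.

List all the kept surfaces in increasing order. From $G_-$ to $G_+$, only boundedly many arcs change. So only boundedly many peripheral discs change, and hence only boundedly many labels.

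Finally, delete all sphere components. These bound balls in the compression bodies. By (b), the balls contain no middles of clean crossings. So clean crossings stay clean and keep their labels. This gives (i) and (ii).

The surfaces in the list, with the $H_i$, cut $M$ into compression bodies. So they are levels of a Morse function with $c_1-c_0\le n$. As $\chi(M)=0$, we also have $c_2-c_3\le n$. Each non-product component of these compression bodies contributes at least one to $c_1-c_0$ or to $c_2-c_3$, unless it is a solid torus. All but at most one of the solid tori must be joined to the rest by a handle that contributes one. So there are at most $4n+1$ non-product components, giving (iii). $\square$

Define the *time* $\theta(c)$ of a crossing to be the largest $j$ for which it is labelled $+$ for $G_j$, or $0$ if there is none. All labels for $G_0$ are $+$, and all labels for $G_s$ are $-$. From (i), (ii), (a) and (c), we obtain the following.

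**(d)** At most $3C$ crossings have any given time.

**(e)** For each $j$, at most $4C$ edges join a crossing of time less than $j$ to one of time at least $j$. For each such edge has an end that is dirty for $G_j$.

## 4. Channels in alternating diagrams

**Definition.** A *channel* $\Omega$ of *length* $m$ is a copy of $J\times[0,m]$ in the diagram sphere, where $J$ is an interval or a circle. Its *sides* $\partial J\times[0,m]$ miss $D$. Its *cuts* $\alpha_i=J\times\{i\}$ are transverse to $D$ and miss the crossings. Each *segment* $J\times[i,i+1]$ contains a crossing. The *width* $k$ is the largest number of points of $D$ on a cut.

The channel is *taut* if every arc or closed curve in $\Omega$ that separates its ends meets $D$ at least $k$ times. It is *full* if no component of $\Omega-D$ meets two cuts, apart from those that contain the sides.

A braid of depth $m$ forms a taut full channel of length $m$.

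A channel determines a submanifold $Z$ of $M$. If $\Omega$ is a rectangle, thicken it slightly and remove a tubular neighbourhood $\mathcal N^*(L)$, a little larger than the one defining $M$. If $\Omega$ is an annulus, extend each cut to a sphere by a disc above and a disc below. Then remove $\mathcal N^*(L)$ from the region between the first and last spheres.

Each cut $\alpha_i$ gives a planar surface $P_i\subset Z$. We write $Z[i,j]$ for the part between $P_i$ and $P_j$, and $\partial_vZ$ for the closure of $\partial Z-(P_0\cup P_m)$. This consists of annuli and tori around the strands. In the rectangular case there is one more annulus, whose core we call $\gamma$.

**Lemma 7.** *Let $\Omega$ be a taut channel that does not contain every crossing of $D$.*

(i) *Each $P_i$ is $\pi_1$-injective in $Z$.*

(ii) *If $Z$ is a product $P_0\times I$ with $\partial_vZ=\partial P_0\times I$, then $D\cap\Omega$ is a braid diagram.*

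*Proof.* By primeness, the width is at least four for an annulus and at least two for a rectangle. In the latter case, join the two sides by a band carrying two extra strands with no crossings. This adds a product to $Z$. So it suffices to treat a taut annular diagram $\Delta$ of width at least four.

Tautness and primeness show that the regions of $\Delta$ are discs, each meeting $\alpha_0$ in at most one interval. They also show that an arc with its ends on $\alpha_0$ that meets $\Delta$ once cuts off a single endpoint and no crossings.

If a triangular region is bounded by $\alpha_0$ and two edges at a crossing, move $\alpha_0$ past that crossing. This removes a braid generator, and preserves tautness and the topology of $Z$. So we may assume that there is no such triangle.

For (i), it suffices by symmetry and the loop theorem to rule out a compression disc $E$ for $P_0$. For (ii), take a curve $\lambda\subset P_m$ around two adjacent punctures, meeting $\alpha_m$ twice, and let $E=\lambda\times I$. In neither case does $E$ contain a curve homotopic to a meridian.

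Make $\partial E$ meet the ends of the channel minimally, and then put $E$ into Menasco's standard position [16]. Thus $E$ meets the bubble at each crossing in saddles, and the parts above and below the diagram in discs. No curve of intersection is a closed curve in one region, or passes the same side of a bubble twice. No curve passes both sides of the same saddle, since this would produce a meridian on $E$. As $\Delta$ is alternating, the bubbles passed by a curve lie alternately to its left and right.

We claim that every disc of $E$ meets $P_0$. Otherwise, some curve of intersection is closed or has both ends on $\alpha_m$. Choose one that is innermost on the side away from $\alpha_0$. No bubble lies on its inner side, since the next curve into that bubble would have to be the same curve. So it passes at most one bubble. This is impossible for a closed curve. It is also impossible for an arc, because by tautness an arc joining the two points of $\lambda\cap\alpha_m$ crosses $\Delta$ at least twice.

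Shrink the saddles of $E$ to vertices. In case (ii), also shrink $\lambda$ to a point, and regard it as a marked point on an edge. The intersection with the diagram sphere is now a graph in a disc. By the claim it is a forest, with four-valent interior vertices and with its leaves on the boundary.

Suppose that this forest is non-empty, and is not a single arc through the marked point. Choose an outermost component, avoiding the marked point if there is more than one component. It is not an arc, by the minimality of $\partial E$. So it has a vertex with three consecutive edges running to the boundary. We can choose this vertex so that the two triangles between these edges avoid the other components and the marked point.

These triangles give two arcs with ends on $\alpha_0$. One meets $\Delta$ only in an under-edge at some crossing, and the other only in an adjacent over-edge. So both edges end on $\alpha_0$, and they bound a triangular region. This contradicts our assumption.

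In case (i) the forest is therefore empty, so $\partial E$ is inessential. In case (ii) it is a single arc, so both regions met by $\lambda$ reach $\alpha_0$. This holds for every choice of $\lambda$. Hence $\Delta$ splits into one-string tangles, and by primeness no crossings remain. $\square$

## 5. Long channels contain level braids

The following result contains Theorem 4.

**Proposition 8.** *Given $n,k,l,r$, there is a computable $m$ with the following property. Suppose that $h\le n$, and that $D$ has $r$ disjoint taut full channels, of width at most $k$ and length at least $m$. Then each has width at most $2n+2$, and contains a subchannel of at least $l$ segments that is a braid of depth at least $l$. If these braids are replaced by any others with the same permutations, the resulting link has $h\le n$.*

*Proof.* Begin by keeping only every $l$th cut. Take the surfaces $G_j$ from Proposition 6.

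**Step 1.** Moving the surfaces off the clean segments.

Given any collection of the $G_j$, we can arrange the following by an ambient isotopy. If all crossings in three consecutive segments are clean for $G_j$, then the part of $Z$ over the central segment misses $G_j$. It lies on the side given by the labels.

To see this, use (c) to choose a point of each $\tau_c$ that lies in the middle for all those surfaces for which $c$ is clean. Slide the saddles away from this point to the ends of $\tau_c$, and straighten the arcs. An arc of $G_j$ joining clean crossings belongs to a peripheral disc, so it can be placed in $\mathcal N^*(L)$.

By fullness, a region meeting the central segment has all its crossings clean, unless it contains a side of the channel. In that case the channel occupies only a thin collar of the region, which the other arcs avoid. So each curve of $G_j\cap\partial B_\pm$ near this segment lies in $\mathcal N^*(L)$, close to one vertex. Move the discs they bound into $\mathcal N^*(L)$, and move the other discs off the segment.

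**Step 2.** Making the sweepout monotone along a channel.

Consider one channel. Choose a crossing $x_i$ in the segment after $\alpha_i$, and put $F_i=G_{\theta(x_i)}$. A *through strand* of a subchannel is a strand joining its two ends. Colour each triple $i<j<p$ by:

- the sign of $\theta(x_j)-\theta(x_i)$;
- the number of through strands between $\alpha_i$ and $\alpha_j$;
- whether $F_p$ has a dirty crossing between $\alpha_i$ and $\alpha_j$;
- whether $F_i$ has a dirty crossing between $\alpha_j$ and $\alpha_p$.

By Ramsey's theorem, we may pass to as long a sequence of cuts as we wish on which the colour is constant. By (d), the times are strictly monotone. Reversing the channel if necessary, we assume that they increase. Each surface has at most $C$ dirty crossings, so the last two answers are both no.

Thus $F_i$ is dirty only in the two segments adjacent to $\alpha_i$. By the definition of time and (c), a clean $x_j$ is labelled $-$ for $F_i$ if $j<i$, and $+$ if $j>i$. Discard the first three and last three cuts, and keep every third one of the rest. Step 1 then gives:

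**(f)** $F_i$ meets $Z$ only in the interior of $Z[i-1,i+1]$. The earlier part of $Z$ is below $F_i$, and the later part is above it.

The number of through strands is the same for all subchannels, which gives:

**(g)** Every through strand of a segment extends to a through strand of the channel. The latter crosses each segment just once.

Divide the cuts into groups of ten. For all but at most $C$ groups, the region between the first and last surfaces of the group is a product. So each channel provides $r$ such groups, with disjoint time intervals.

We can select one group from each channel so that the selected time intervals are disjoint. To do so, repeatedly select the interval that ends first, and discard its channel and any intervals that it meets. Each remaining channel loses at most one interval at each stage. Apply Step 1 to the surfaces of all the selected groups at once.

**Step 3.** Spanning annuli.

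Number the cuts of one selected group from $0$ to $9$, and now let $Z=Z[1,8]$. By (f), $Z$ lies in the product $N'$ between $F_0$ and $F_9$. The surfaces $F_2$ and $F_7$ are incompressible in $N'$. They meet $Z$ only in $Z[1,3]$ and $Z[6,8]$ respectively.

Remove by isotopy the curves of $(F_2\cup F_7)\cap\partial_vZ$ that are inessential in $\partial_vZ$. The balls used miss $P_1$, $P_8$ and $Z[3,6]$, since these contain meridians. So the properties just stated persist. Let $N$ be the component of the region between $F_2$ and $F_7$ that contains $Z[3,6]$. It is a product, and it misses $P_1$ and $P_8$.

No closed strand lies between $\alpha_3$ and $\alpha_6$. For its torus in $\partial_vZ$ would lie in the interior of $N$. Both ends of the product $N$ are connected and meet $Z$, so all of $\partial N$ would lie outside this torus. Then $N$ would contain a component of $L$.

By (g), every strand meeting the segment between $\alpha_4$ and $\alpha_5$ is therefore part of a through strand of the group. The corresponding component of $\partial_vZ\cap N$ is an annulus running from $F_2$ to $F_7$. These *spanning annuli* are incompressible, since their cores are meridians. In the rectangular case there is one more spanning annulus, with core $\gamma$.

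**Step 4.** The middle segment is a level braid.

Suppose first that the channel is annular, or that $\gamma$ is essential in $N'$. Then all the spanning annuli are incompressible, and so are vertical in some product structure on $N$. Cut $N$ along them. The component containing $Z[4,5]$ has the form $\Sigma\times I$. The surfaces $P_4$ and $P_5$ are properly embedded in it, with their boundaries in $\partial\Sigma\times I$.

They are $\pi_1$-injective in $N$. For take a null-homotopy in $N$ of a loop in $P_4$ or $P_5$, transverse to $\partial_vZ$. It misses $P_1$ and $P_8$. Each component of $\partial_vZ$ is $\pi_1$-injective in $N'$, so each curve of intersection is null-homotopic in $\partial_vZ$. Hence the loop is null-homotopic in $Z$, and Lemma 7(i) applies.

An incompressible surface in $\Sigma\times I$ with essential boundary in $\partial\Sigma\times I$ is horizontal, unless it is a boundary-parallel annulus [21, §3]. So $P_4$ and $P_5$ are horizontal, and $Z[4,5]$ is a product. By Lemma 7(ii), the segment is a braid.

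Now suppose that the channel is rectangular and $\gamma$ is null-homotopic in $N'$. The square complex dual to the polyhedral decomposition is non-positively curved ([22], [3, Chapter II.5]). The curve $\gamma$ is represented in it by the two edges dual to the regions containing the sides. A CAT(0) square complex has no pair of edges with the same endpoints, so these two regions coincide.

By fullness, this region meets our subchannel only along the two sides. So a band in it joins the sides to form a taut annular channel. Its submanifold $\hat Z$ is obtained from $Z$ by attaching a 2-handle along $\gamma$.

The ends of the spanning annulus with core $\gamma$ bound discs in $F_2$ and $F_7$. So this annulus cuts off a ball from $N$. The ball contains no meridian, so it misses $Z[4,5]$ and the other spanning annuli. Cap off $P_4$ and $P_5$ with disjoint discs in this ball, and cut $N$ along the other spanning annuli only.

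The argument above now applies, with null-homotopies taken in $\hat Z$. It shows that the capped surfaces are horizontal, and that the segment of the annular channel is a braid. One region runs its whole length, so it is a braid in the rectangle.

In every case, $P_4$ lies in a surface isotopic to a level of $N$. Also $P_4$, capped off if necessary, is homeomorphic to a component of $F_2$ cut along essential curves. So its Euler characteristic is at least $-2n$, and the width is at most $2n+2$.

The braid contains at least $l$ of the original segments. Each original cut meets each of its strands once, so these segments are braids too. By fullness, each involves every generator. So the depth is at least $l$.

**Step 5.** Changing the braids.

Any other braid with the same permutation is obtained by inserting a pure braid at $\alpha_4$. The effect on $M$ is to cut along $P_4$ and reglue by a homeomorphism that fixes $\partial P_4$. As $P_4$ lies in a level of $N'$, the reglued $N'$ is still a product.

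The products $N'$ for the $r$ channels are disjoint, and the rest of $M$ is unchanged. Use the old Morse function outside these products, and one with no critical points inside them. This shows that the new link has $h\le n$. $\square$

## 6. Covering the diagram by boxes

*Proof of Theorem 3.* Put $K=2n+2$. Choose disjoint braid boxes in $D$, each with at most $K$ strands and depth at least $K$. Call these boxes, and the crossings outside them, *objects*. Make the choice so that the number of objects is least. We assume that this number is very large, and find a better choice. A channel will be called *admissible* if its cuts and sides miss the boxes. Then each of its segments contains an object.

**Step 1.** Finding a long admissible channel.

Order the objects by the time of one chosen crossing in each. Let $j$ be the time of the $i$th object. The crossings in a box form a connected subgraph. So by (d) and (e), at most $7C$ objects contain a crossing of time $j$, or crossings with times on both sides of $j$. By (e) again, at most $k_0=4C+14CK$ edges join the first $i$ objects to the others.

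Take nested regular neighbourhoods of the first $i$ objects together with the edges joining them, for all $i$. Consider those boundary curves that meet $D$. They are disjoint, and each meets $D$ at most $k_0$ times. Each complementary region contains at most one object and has at most $2k_0$ boundary curves.

The dual tree thus has bounded valence, and very many vertices containing objects. Pass to the subtree spanned by these vertices, and suppress its valence two vertices that contain no object. The result has a very long path. This gives a very long admissible annular channel of width at most $k_0$.

**Step 2.** Minimal cuts can avoid the boxes.

Let a box have $k\le K$ strands. Divide its crossings into two sets, with $y$ edges of the box running between them. We claim that one of the sets is attached to at most $y$ of the $2k$ ends of the box.

This is clear if $y\ge k$. If $y<k$, then one of the $K$ subwords involving every generator lies entirely in one set. Every strand meets a crossing of this subword. So each end attached to the other set accounts for a different one of the $y$ edges. This proves the claim.

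It follows that, in a set of edges separating the two ends of an admissible channel, we can move each box wholly to one side without increasing the number of edges. So if such a channel is not taut, it contains a narrower separating arc or curve that misses the boxes.

**Step 3.** Making the channel taut and full.

We claim that any sufficiently long admissible channel of width $k$ contains a taut full admissible channel of prescribed length and width at most $k$. We use induction on $k$, treating rectangles before annuli.

Divide the channel into many long blocks. If every block contains a separating arc or curve meeting $D$ fewer than $k$ times, choose one in every third block, using Step 2. These form a long channel of smaller width, and induction applies. Otherwise some block is taut.

In this block, keep every $p$th cut, for a large $p$. If the result is full, we are done. If not, some component of the complement of $D$, containing no side, meets $p$ consecutive cuts. By tautness it meets each in one interval. So it contains an arc crossing each of these cuts once, and we can choose this arc to miss the boxes.

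Cut along the arc. An annulus becomes a rectangle of the same width. A rectangle becomes two narrower rectangles, one of which has objects in at least half of these segments. In both cases induction applies.

**Step 4.** Merging objects.

Apply Proposition 8, with $r=1$ and $l=K$, to the channel from Step 3. It contains a braid with at most $K$ strands and depth at least $K$. This braid is a union of at least $K\ge2$ segments, each containing an object. Replace all the objects inside it by this one box. The number of objects has decreased, which is a contradiction. All the bounds used are computable. $\square$

*Proof of Corollary 2.* By Theorem 1, it suffices to decide in linear time whether $D$ is a filling of a fixed template. Encode $D$ as a graph, with the cyclic order of the half-edges and the over-strand recorded at each crossing. The fillings of a fixed template have bounded tree-width.

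Being a filling is expressible in monadic second-order logic. One colours each crossing by its box and generator, and each half-edge by its position and direction in the braid. One then requires that the colours match along edges, that each position forms a single path, and that no box contains a directed cycle. Finally, one requires that the strands induce the given bijections, and that the remaining edges and crossings are those of the template.

Bodlaender's algorithm [1] tests for bounded tree-width, and finds a tree-decomposition, in linear time. Courcelle's theorem [6] then decides the formula in linear time. $\square$

We end by showing that, for tunnel number, $\mathcal T_n$ can be computed from $n$. Fix a template of the allowed size, with $r$ boxes. Call a filling *deep* if every braid has depth at least $d(n,r)$. By Theorem 4, either all the deep prime alternating fillings have tunnel number at most $n$, or none does. The tunnel number of any one of them is computable by [12], since it is hyperbolic or a $(2,q)$-torus link [16]. So it is enough to show that, if such a filling exists, then there is one of computable size.

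In each braid, retain the first and last occurrence of every generator, and enough other letters to witness depth $d(n,r)$. Between retained letters, delete subwords with trivial permutation until every gap has length less than $k!$, where $k$ is the number of strands. The diagram stays alternating, because the sign of each generator is determined by its index.

It also stays prime. A connected diagram with at least three crossings is reduced and prime exactly when no two regions share two edges. As the depth is at least three, the deletions could affect this only for a region inside a box that is adjacent, on both its sides, to regions reaching the boundary of the box. Whether this happens depends only on the order of the first and last occurrences of the generators, and we have preserved that order.

## References

1. H. BODLAENDER, *A linear-time algorithm for finding tree-decompositions of small treewidth*, SIAM J. Comput. **25** (1996) 1305–1317.
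2. M. BOILEAU and H. ZIESCHANG, *Nombre de ponts et générateurs méridiens des entrelacs de Montesinos*, Comment. Math. Helv. **60** (1985) 270–279.
3. M. BRIDSON and A. HAEFLIGER, *Metric spaces of non-positive curvature*, Springer (1999).
4. A. CASSON and C. GORDON, *Reducing Heegaard splittings*, Topology Appl. **27** (1987) 275–283.
5. F. CASTELLANO-MACÍAS and N. OWAD, *The tunnel number of all 11 and 12 crossing alternating knots*, arXiv:1908.01693.
6. B. COURCELLE, *The monadic second-order logic of graphs I*, Inform. and Comput. **85** (1990) 12–75.
7. J. HASS, A. THOMPSON and A. TSVIETKOVA, *The number of surfaces of fixed genus in an alternating link complement*, arXiv:1508.03680.
8. C. HAYASHI and K. SHIMOKAWA, *Thin position of a pair (3-manifold, 1-submanifold)*, Pacific J. Math. **197** (2001) 301–324.
9. Y. JANG, *Classification of 3-bridge arborescent links*, Hiroshima Math. J. **41** (2011) 89–136.
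10. J. JOHNSON, Y. MINSKY and Y. MORIAH, *Heegaard splittings with large subsurface distances*, Algebr. Geom. Topol. **10** (2010) 2251–2275.
11. M. LACKENBY, *Classification of alternating knots with tunnel number one*, arXiv:math/0103217.
12. M. LACKENBY, *An algorithm to determine the Heegaard genus of simple 3-manifolds*, Algebr. Geom. Topol. **8** (2008) 911–934.
13. M. LACKENBY, *Elementary knot theory*, Lectures on Geometry, Oxford Univ. Press (2017) 29–64.
14. M. LUSTIG and Y. MORIAH, *Generalized Montesinos knots, tunnels and N-torsion*, Math. Ann. **295** (1993) 167–189.
15. W. MENASCO, *Polyhedra representation of link complements*, Contemp. Math. **20** (1983) 305–325.
16. W. MENASCO, *Closed incompressible surfaces in alternating knot and link complements*, Topology **23** (1984) 37–44.
17. J. H. RUBINSTEIN, *Polyhedral minimal surfaces, Heegaard splittings and decision problems for 3-dimensional manifolds*, Proceedings of the Georgia Topology Conference, Amer. Math. Soc. (1997) 1–20.
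18. M. SCHARLEMANN and A. THOMPSON, *Thin position for 3-manifolds*, Contemp. Math. **164** (1994) 231–238.
19. M. STOCKING, *Almost normal surfaces in 3-manifolds*, Trans. Amer. Math. Soc. **352** (2000) 171–207.
20. A. STOIMENOW, *Knots of genus one or on the number of alternating knots of given genus*, Proc. Amer. Math. Soc. **129** (2001) 2141–2156.
21. F. WALDHAUSEN, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. **87** (1968) 56–88.
22. C. WEINBAUM, *The word and conjugacy problems for the knot group of any tame, prime, alternating knot*, Proc. Amer. Math. Soc. **30** (1971) 22–26.
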